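# Convex level sets, analyticity and the Brunn–Minkowski inequality for homogeneous Hessian equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the real and complex homogeneous $k$-Hessian equations for every $1\le k\le n-1$. We prove that the potential of a convex ring, the exterior potential of a convex body and the Green function of a convex domain have convex sublevel sets. If the boundary is smooth and positively curved, these functions are smooth up to the boundary and real analytic, although the equation is degenerate. We also prove the Brunn–Minkowski inequality for $k$-Hessian capacity, and determine the equality case for smooth positively curved bodies.

## 1. Introduction

### Known results

Gabriel [11] and Lewis [18] proved that Green functions and capacitary potentials of convex sets have convex level sets. Borell [2] proved the Brunn–Minkowski inequality for Newtonian capacity, and Caffarelli, Jerison and Lieb [5] settled its equality case. These results extend to the $p$-Laplacian [18, 8].

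For the Hessian operators $\sigma_k$ with $1<k<n$, the picture is as follows.

* For $\sigma_k(D^2u)=1$ and $k\le n/2$, level sets can be nonconvex in convex rings (Wang–Xiao [25]) and outside convex bodies (Wang–Wang–Wang [24]). The paper [24] also reproves the positive result for harmonic functions.
* In convex domains, Li, Ma, Qiu and Salani [19] proved convexity and Brunn–Minkowski inequalities for the $\sigma_2$ eigenvalue and torsion problems. They also showed that convexity of level sets fails for $\sigma_3(D^2u)=1$ in $\mathbb R^4$.
* For the homogeneous equation $\sigma_k=0$, the known regularity is $C^{1,1}$, on classes of domains larger than the uniformly convex ones. See Ma–Zhang [21] and Xiao [26] for rings and exterior domains, Gao–Ma–Zhang [12] for the Green function, and Gao–Ma–Yu–Zhang [13] for the complex Green function. For the complex Monge–Ampère equation ($k=n$), smoothness on strongly convex domains is Lempert's theorem [17].

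We show that the theorems of Gabriel–Lewis, Borell and Lempert all have counterparts for every $k<n$.

### Setting

Fix $1\le k\le n-1$. We treat two cases together, with $A$ a real symmetric $N\times N$ matrix.

* **Real case.** $N=n$ and $P(A)=\sigma_k(A)$.
* **Complex case.** $\mathbb R^N=\mathbb C^n$ with complex structure $J$. Put $A^c=\frac12(A+J^TAJ)$, regarded as a Hermitian $n\times n$ matrix, and $P(A)=\sigma_k(A^c)$. Thus $P(D^2u)=2^k\sigma_k(u_{i\bar j})$.

Let $\Gamma$ be the component of $\{P>0\}$ containing $I$. The equation $P(D^2u)=0$ for admissible $u$ is
$$D^2u\in\partial\Gamma. \tag{1}$$
A *solution* is a continuous viscosity solution. A $C^2$ function is a subsolution if $D^2u\in\overline\Gamma$ and a supersolution if $D^2u\notin\Gamma$. Put
$$\alpha=2-\frac Nk<1,\qquad \Phi(r)=\begin{cases}r^\alpha/\alpha,&\alpha\ne0,\\ \log r,&\alpha=0,\end{cases}\qquad \omega(r)=\min(1,r^\alpha).$$
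We also write $\Phi,\omega$ for $\Phi(|x|),\omega(|x|)$. Then $\Phi$ solves (1) away from the origin.

A *convex body* is a compact convex set with nonempty interior. It is $C^\infty_+$ if its boundary is smooth with positive principal curvatures. A function $u$ is *regular* if it is $C^\infty$ up to the boundary (away from the pole, if there is one), $Du\neq0$, and $D^2u$ is positive definite on $Du^\perp$.

### New results

**Theorem A (rings).** *Let $K_0\subset\operatorname{int}K_1$ be convex bodies. There is a unique solution $u$ of (1) in $\operatorname{int}K_1\setminus K_0$ with $u=i$ on $\partial K_i$. Extend it by $0$ in $K_0$ and by $1$ outside $K_1$.*

1. *The sets $\{u\le t\}$ are convex.*
2. *If $K_0,K_1$ are $C^\infty_+$, then $u$ is regular in the closed ring and real analytic in the open ring.*
3. *If $u,v,w$ belong to the rings $(K_0,K_1)$, $(L_0,L_1)$, $(K_0+L_0,K_1+L_1)$, then $\{u\le t\}+\{v\le t\}\subset\{w\le t\}$.*

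**Theorem B (exterior potentials and Green functions).** *Let $K$ be a convex body with $0\in\operatorname{int}K$. Let $D$ be either $\mathbb R^N\setminus K$, with "end" $\infty$, or $\operatorname{int}K\setminus\{0\}$, with end $0$. There is a unique solution $u_K$ of (1) in $D$ that is constant on $\partial K$ and satisfies*
$$u_K=\Phi+o(\omega)\quad\text{at the end}.$$
*Its sublevel sets, with $K$ or $\{0\}$ respectively added, are convex. If $K$ is $C^\infty_+$, then $u_K$ is regular, and real analytic in $D$.*

Write the boundary value of $u_K$ as $\Phi(R^+(K))$ in the exterior case and as $\Phi(R^-(K))$ in the punctured case. Both radii are homogeneous of degree one, and $R^+$ is translation invariant.

If $k<N/2$, which is always so in the complex case, the exterior function $u_K/|\Phi(R^+(K))|$, extended by $-1$ on $K$, is the equilibrium potential of $K$. The total mass of its Hessian measure is the $k$-Hessian capacity, and we check in Section 5 that
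$$\operatorname{Cap}_k(K)=c\,R^+(K)^{N-2k}, \tag{2}$$
with $c>0$ independent of $K$.

**Theorem C (Brunn–Minkowski).** *For convex bodies $K,L$, containing $0$ in their interiors in the case of $R^-$,*
$$R^\pm(K+L)\ge R^\pm(K)+R^\pm(L).$$
*In particular, for $k<N/2$,*
$$\operatorname{Cap}_k(K+L)^{\frac1{N-2k}}\ge \operatorname{Cap}_k(K)^{\frac1{N-2k}}+\operatorname{Cap}_k(L)^{\frac1{N-2k}}.$$
*For $C^\infty_+$ bodies, equality holds for $R^+$ if and only if $K$ and $L$ are homothetic.*

Two consequences follow. First, the inner radius $x\mapsto R^-(K-x)$ is concave on $\operatorname{int}K$; for $k=1$ see [7]. Second, averaging $K$ over $O(n)$ or $U(n)$ shows that balls maximize $R^+$ among convex bodies of given mean width.

To my knowledge, the convexity, smoothness and Brunn–Minkowski assertions are new for all $2\le k\le n-1$ in both cases. I do not settle the equality case for nonsmooth bodies.

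Section 7 shows that Theorem A(2) needs a curvature hypothesis, in contrast with the harmonic case. It also answers Question 1.1 of [24] in the remaining range $n/2<k<n$.

The proofs rest on the fact that (1) has two convexity structures. Sums of solutions are subsolutions, and this bounds the curvatures of level sets from above. Minkowski sums of solutions turn out to be supersolutions, and this bounds them from below. The two bounds together make the equation uniformly elliptic along the solution.

## 2. The structure of the equation

Let $\mathbb G$ be $O(n)$ in the real case and $U(n)$ in the complex case, with Lie algebra $\mathfrak g$. Since $\mathbb G$ is transitive on the unit sphere $S$,
$$\text{for }\theta\in S,\ \xi\perp\theta,\text{ there is }X\in\mathfrak g\text{ with }X\theta=\xi,\ |X|\le C|\xi|. \tag{3}$$

A real homogeneous polynomial $Q$ is *hyperbolic in the direction $e$* if $Q(e)\ne0$ and $\zeta\mapsto Q(x+\zeta e)$ has only real zeros for every real $x$. Gårding's theorem [14] says that then
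$$\{x:Q(x+\zeta e)\neq0\text{ for all }\zeta\ge0\}$$
is the component of $\{Q\ne0\}$ containing $e$, that it is a convex cone, and that $Q$ is hyperbolic in every direction in this cone.

Our $P$ is hyperbolic in the direction $I$. So $\Gamma$ is a convex cone containing the positive definite matrices, and
$$P(A+iB)\ne0\quad\text{for real symmetric }A,B\text{ with }B\text{ definite}. \tag{4}$$

The comparison principle holds for (1) on bounded open sets [15]. Solutions are subharmonic. They are preserved by translations, dilations, $\mathbb G$, increasing affine changes of $u$, and locally uniform limits.

For $\theta\in S$, expansion of minors gives
$$P(A+s\,\theta\theta^T)=P(A)+s\,p_\theta(A). \tag{5}$$
Here $p_\theta(A)$ is $\sigma_{k-1}(A|_{\theta^\perp})$ in the real case and $\frac12\sigma_{k-1}(A^c|_{(\mathbb C\theta)^\perp})$ in the complex case. It depends only on $A|_{\theta^\perp}$.

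If $A|_{\theta^\perp}>0$, then $p_\theta(A)>0$, and $A+s\theta\theta^T>0$ for large $s$. Hence such an $A$ lies in $\Gamma$, on $\partial\Gamma$, or outside $\overline\Gamma$, according as $P(A)$ is positive, zero or negative.

Let $\mathcal E$ be the set of matrices $A$ with $P(A)=0$ that are positive definite on some hyperplane.

**Lemma 1.** *If $A\in\mathcal E$, then the gradient $P'(A)$ is positive definite. Moreover $\langle P'(A),A\rangle=0$, and $\langle P'(A),B\rangle\ge0$ for all $B\in\overline\Gamma$.*

*Proof.* The matrix $A$, or $A^c$, has $n-1$ positive eigenvalues $\lambda'=(\lambda_1,\dots,\lambda_{n-1})$. The last eigenvalue is $\lambda_n=-\sigma_k(\lambda')/\sigma_{k-1}(\lambda')$. We have $\partial_n\sigma_k=\sigma_{k-1}(\lambda')>0$. For $i<n$, let $\mu$ be $\lambda'$ with $\lambda_i$ omitted. Then
$$\partial_i\sigma_k=\frac{\sigma_{k-1}(\mu)^2-\sigma_k(\mu)\sigma_{k-2}(\mu)}{\sigma_{k-1}(\lambda')}>0$$
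by Newton's inequality, because $k-1\le n-2$. The other two claims follow from Euler's identity and from $P(A+\varepsilon B)\ge0$ for $\varepsilon>0$. ∎

### Support functions

We use the support function of the level sets, as in Longinetti–Salani [20]. Let $u$ be regular in a ring, with constant values $t_0<t_1$ on $\partial K_0,\partial K_1$. Its level sets are embedded spheres with positive curvatures, so they bound convex bodies $\Omega_t$.

Let $h(\theta,t)$ be the support function of $\Omega_t$. With $\nabla$ the covariant derivative on $S$, put
$$\tau=h_t>0,\qquad q=\nabla h_t,\qquad b=\nabla^2h+hI>0.$$
Conversely, every smooth $h$ with $\tau>0$ and $b>0$ describes a regular function.

At the point $x=\nabla h+h\theta$ we have $Du=\theta/\tau$ and $dx=b\,d\theta+(q+\tau\theta)\,dt$. Hence
$$dx\cdot d(Du)=\tau^{-1}\big(b(d\theta,d\theta)-h_{tt}\,dt^2\big).$$
In the splitting $\theta^\perp\oplus\mathbb R\theta$, this says
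$$D^2u=\tau^{-2}\,T\Big(\frac b\tau,\frac q\tau,\frac{h_{tt}}\tau\Big),\qquad T(b,q,s)=\begin{pmatrix}b^{-1}&-b^{-1}q\\-q^Tb^{-1}&q^Tb^{-1}q-s\end{pmatrix}. \tag{6}$$

Fix $\theta$. For $b>0$ and $\tau>0$ define
$$g(b,q)=\frac{P(T(b,q,0))}{p_\theta(T(b,q,0))}=\max\{s:T(b,q,s)\in\overline\Gamma\},\qquad G(b,q,\tau)=\tau\,g\Big(\frac b\tau,\frac q\tau\Big).$$
By (5) and (6), $u$ is a solution if and only if
$$h_{tt}=G(b,q,\tau), \tag{7}$$
and a supersolution if and only if $h_{tt}\ge G$.

The matrix $T(b,q,0)$ is positive semidefinite and nonincreasing in $b$. So $g\ge0$ and $g$ is nonincreasing in $b$. In particular, **for a solution, $h$ is convex in $t$**. Also $g(\lambda b,q)=\lambda^{-1}g(b,q)$.

**Lemma 2.** *The function $g$ is convex. Consequently $G$ is convex and homogeneous of degree one, hence subadditive.*

*Proof.* Regard $T$ as a function of $H=\begin{pmatrix}b&q\\q^T&s\end{pmatrix}$. Let $H$ be complex symmetric with $\operatorname{Im}H>0$, so that $b$ is invertible.

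Given $0\neq z=(\xi,\eta)\in\mathbb C^{N-1}\times\mathbb C$, put $y'=b^{-1}(\xi-\eta q)$, $y=(y',\eta)\ne0$ and $\mu=q^Ty'+s\eta$. Then $Hy=(\xi,\mu)$ and $T(H)z=(y',-\mu)$. Therefore
$$\operatorname{Im}\big(\bar z^{\,T}T(H)z\big)=-\operatorname{Im}\big(\bar y^{\,T}Hy\big)<0.$$
Thus $\operatorname{Im}T(H)<0$. By (4) and complex conjugation, the real polynomial
$$Q(H)=(\det b)^kP(T(H))$$
has no zeros with $\operatorname{Im}H$ definite.

Let $d=\deg Q$ and $\widehat Q(H,\tau)=\tau^dQ(H/\tau)$. For real $\tau\neq0$, the polynomial $\widehat Q(\cdot,\tau)$ has no zeros with $\operatorname{Im}H$ definite. By Hurwitz's theorem, neither has the nonzero polynomial $\widehat Q(\cdot,0)$. In particular $\widehat Q(I,0)=i^{-d}\widehat Q(iI,0)\ne0$, and $\widehat Q$ is hyperbolic in the direction $(I,0)$. By Gårding's theorem, the slice $\tau=1$ of its cone,
$$\mathcal C=\{H:\ Q(H+\zeta I)\ne0\text{ for all }\zeta\ge0\},$$
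is convex.

If $b>0$ and $\zeta\ge0$, then $Q(H+\zeta I)$ has the sign of $g(b+\zeta I,q)-s-\zeta$. This quantity decreases strictly to $-\infty$ as $\zeta$ increases. Hence
$$\mathcal C\cap\{b>0\}=\{b>0,\ s>g(b,q)\}.$$
So the strict epigraph of $g$ is convex. The function $G$ is the perspective of $g$ and is therefore convex too. ∎

*Credit.* In the real case one computes $g=\big(\sigma_{l-1}(b)+q^T\sigma_l'(b)q\big)/\sigma_l(b)$ with $l=n-k$. Lemma 2 then also follows from the convexity theorem that He, Xu and Zhang [16] proved for the Gursky–Streets equation. Hyperbolic polynomials are used for $\sigma_2$ convexity problems in [19]. The homogenization step is standard in the theory of stable polynomials [3].

**Lemma 3.** *Let $h^1,h^2,h$ describe regular solutions for $t_0\le t\le t_1$. Then $h^1+h^2$ describes a regular supersolution. If $h^1+h^2\le h$ at $t_0$ and $t_1$, then $h^1+h^2\le h$ for all $t$.*

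*Proof.* The first claim is (7) together with subadditivity. Let $w$ be this supersolution and $u$ the solution described by $h$, both extended by constants. Outside the open set $U=\{w<t_1\}\cap\{u>t_0\}$ we trivially have $w\ge u$. By hypothesis $U$ lies in both open rings, so comparison gives $w\ge u$ in $U$ as well. ∎

## 3. A priori estimates

Call a $C^\infty_+$ body $K$ *$M$-round at scale $r$* if $B_{r/M}\subset K\subset B_{Mr}$, its principal radii lie in $[r/M,Mr]$, and its support function has $C^5(S)$ norm at most $Mr$.

**Proposition 4.** *Let $K_i$ be $M$-round at scale $r_i$, with $r_1\ge2r_0$ and $(1+1/M)K_0\subset K_1$. Let $u$ be a regular solution with $u=t_i:=\Phi(r_i)$ on $\partial K_i$. Then*
$$\Phi(|x|/M)\le u\le\Phi(M|x|), \tag{8}$$
*and, with positive constants depending only on $n,k,M$,*
$$|Du|\asymp|x|^{\alpha-1},\qquad |D^2u|\le C|x|^{\alpha-2},\qquad D^2u|_{Du^\perp}\ge c|x|^{\alpha-2}I. \tag{9}$$

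*Proof.* Comparison gives (8), using only $B_{r_i/M}\subset K_i\subset B_{Mr_i}$. Thus
$$B_{r/M}\subset\Omega_{\Phi(r)}\subset B_{Mr}\qquad(r_0\le r\le r_1),$$
and $h\asymp|x|$. The statement is invariant under dilations, because $\Phi(\lambda r)$ is an increasing affine function of $\Phi(r)$.

By Lemma 1, the operator $\mathcal L=\langle P'(D^2u),D^2\,\cdot\,\rangle$ is elliptic. It annihilates $u$ and affine functions. By the symmetries of (1), it annihilates $(e+Zx)\cdot Du$ for $e\in\mathbb R^N$ and $Z\in\mathfrak g\oplus\mathbb RI$.

Put $W=\alpha u$ if $\alpha\ne0$, and $W=1$ if $\alpha=0$. Then $\mathcal LW=0$ and $W\asymp|x|^\alpha$.

*Step 1: radii of curvature.* For $X\in\mathfrak g$ with $|X|\le1$,
$$\tfrac12h(e^{\varepsilon X}\theta,t)+\tfrac12h(e^{-\varepsilon X}\theta,t)\le(1+C\varepsilon^2)\,h(\theta,t)$$
holds at $t=t_0,t_1$. Each of the three terms describes a solution, so by Lemma 3 the inequality holds for all $t$. Letting $\varepsilon\to0$ gives $b(X\theta,X\theta)+x\cdot X^2\theta\le2Ch$. By (3),
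$$b\le C|x|\,I. \tag{10}$$

*Step 2: the gradient.* We use convexity of $h$ in $t$, the identity $|Du|=1/h_t$, and the fact that $u$, extended by $t_0$ in $K_0$, is subharmonic in $K_1$.

First scale so that $r_0=1$. Then
$$h_t(\cdot,t_0)\le\frac{h(\cdot,\Phi(2))-h(\cdot,t_0)}{\Phi(2)-\Phi(1)}\le C.$$
In $(1+1/M)K_0\setminus K_0$, the function $u$ lies below the harmonic function with boundary values $t_0$ and a large constant $C$. So $|Du|\le C$ on $\partial K_0$.

Next scale so that $r_1=1$. With $r=\max(r_0,1/(2M^2))$,
$$h_t(\cdot,t_1)\ge\frac{h(\cdot,t_1)-h(\cdot,\Phi(r))}{\Phi(1)-\Phi(r)}\ge c.$$
In $K_1\setminus B_{1/(2M)}$, the function $u$ lies below the harmonic function with boundary values $\Phi(1/2)$ and $\Phi(1)$. Hopf's lemma gives $|Du|\ge c$ on $\partial K_1$.

Thus $x\cdot Du=h|Du|\asymp W$ on the whole boundary. The maximum principle for $\mathcal L$ extends this to the ring. Hence $|Du|\asymp|x|^{\alpha-1}$. Since $D^2u|_{Du^\perp}=|Du|\,b^{-1}$, the last estimate in (9) follows from (10).

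*Step 3: second derivatives on the boundary.* Let $x_0\in\partial K_i$ and scale so that $r_i=1$. Let $\nu$ be the outer normal of $K_i$ and $\theta=\nu(x_0)$. The tangential block $|Du|\,d\nu$ of $D^2u(x_0)$ is comparable to $I$.

For a unit vector $e\perp\theta$, use (3) to choose $X\in\mathfrak g$ with $X\theta=d\nu(e)$. Following [6], put $V=e+X(x-x_0)$. The function $V\cdot\nu$ on $\partial K_i$ vanishes at $x_0$. So does its derivative in any tangent direction $\xi$, which equals $X\xi\cdot\theta+e\cdot d\nu(\xi)$. Hence
$$|V\cdot Du|\le C|x-x_0|^2\quad\text{on }\partial K_i.$$

Consider the collar $\{t_0\le u\le\Phi(2)\}$ if $i=0$, or $\{\Phi(1/2)\le u\le t_1\}$ if $i=1$. There $|x|\asymp1$ and $|V\cdot Du|\le C$. The function
$$\beta=\theta\cdot(x_0-x)+\Lambda|u-t_i|$$
satisfies $\mathcal L\beta=0$, and $\beta\ge c|x-x_0|^2$ on $\partial K_i$. For a controlled large $\Lambda$, we also have $\beta\ge1$ on the other boundary component of the collar.

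Therefore $|V\cdot Du|\le C\beta$ in the collar. Differentiating at $x_0$ gives $|u_{e\theta}|\le C$. Finally, (5) and $p_\theta(D^2u)\ge c$ give $|u_{\theta\theta}|\le C$.

*Step 4: second derivatives inside.* Let $Z\in\mathfrak g\oplus\mathbb RI$ with $|Z|\le1$. The functions $u_\varepsilon(x)=u(e^{\varepsilon Z}x)$ are solutions, so $\mathcal Lu_\varepsilon\ge0=\mathcal Lu_0$ by Lemma 1. Hence
$$v=\partial_\varepsilon^2u_\varepsilon|_{\varepsilon=0}=D^2u(Zx,Zx)+Du\cdot Z^2x$$
satisfies $\mathcal Lv\ge0$. By Steps 2 and 3, $v\le CW$ on the boundary, and therefore everywhere.

By (3), the vectors $Zx$ fill a ball of radius $c|x|$. So $D^2u\le C|x|^{\alpha-2}I$. Since $\Delta u\ge0$, the proof is complete. ∎

**Uniform ellipticity.** By (9), $|x|^{2-\alpha}D^2u$ stays in a compact set $\mathcal E_0\subset\mathcal E$ depending only on $n,k,M$. Enlarge $\mathcal E_0$ to contain $D^2\Phi(x)$ for $|x|=1$. By Lemma 1,
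$$F(B)=\min_{A\in\mathcal E_0}\langle P'(A),B\rangle$$
is concave, positively homogeneous and uniformly elliptic, and
$$F(D^2u)=0=F(D^2\Phi). \tag{11}$$

Solutions of such equations satisfy $C^{2,\gamma}$ estimates in the interior and up to smooth boundaries with smooth data. This is the Evans–Krylov theorem; see [4, Theorem 6.6] and [22]. Schauder theory for $P(D^2u)=0$ then gives estimates of all orders. Smooth solutions of analytic elliptic equations are analytic [10], so regular solutions are analytic in the interior.

## 4. Proof of Theorem A

Uniqueness is the comparison principle. Assume $0\in\operatorname{int}K_0$.

**Smooth bodies.** For $0\le s\le1$, consider the rings
$$K_0^s=(1-s)\overline B_1+sK_0,\qquad K_1^s=(1-s)\overline B_2+sK_1,$$
with boundary values $\Phi(1)$ and $\Phi(2)$. They satisfy the hypotheses of Proposition 4 with a single $M$. Consider the set of $s$ for which a regular solution exists.

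* It contains $0$, with solution $\Phi$.
* It is open. The linearization $\mathcal L$ is uniformly elliptic with no zero-order term, so the implicit function theorem solves $P(D^2u)=0$ on nearby rings. The conditions $Du\ne0$ and $D^2u|_{Du^\perp}>0$ are open in $C^2$, and by (5) they guarantee $D^2u\in\partial\Gamma$.
* It is closed, by (9) and the higher estimates above.

So the set contains $1$. An affine change of $u$ proves (2), and (1) for smooth bodies. Lemma 3 gives (3) for smooth bodies.

**General bodies.** We need a modulus of continuity that does not depend on curvature.

**Lemma 5.** *Suppose $B_{1/M}\subset K_0$ and $(1+1/M)K_0\subset K_1\subset B_M$. A regular solution with boundary values $0,1$, extended by constants, has a modulus of continuity depending only on $N$ and $M$.*

*Proof.* The solution lies below the harmonic function with values $0,1$ in the ring $(K_0,(1+1/M)K_0)$. That function has a uniform modulus of continuity at $\partial K_0$, by the uniform cone condition. So for $0<\eta<1$ there is $\delta=\delta(\eta,N,M)>0$ with $h(\cdot,\eta)-h(\cdot,0)\ge\delta$.

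By convexity in $t$, we get $h(\cdot,t+\eta)-h(\cdot,t)\ge\delta$ for $0\le t\le1-\eta$. Hence $|x-y|\le\delta$ implies $u(y)\le u(x)+\eta$. ∎

Approximate the given bodies by $C^\infty_+$ bodies. By Lemma 5, a subsequence of the solutions converges uniformly to a solution in the given ring. Assertions (1) and (3) are equivalent to
$$u((1-\lambda)x+\lambda y)\le\max(u(x),u(y)),\qquad w(x+y)\le\max(u(x),v(y)),$$
and these inequalities pass to the limit. ∎

## 5. Proof of Theorem B

Near the end of $D$, one of two alternatives holds:

(a) $\omega=\alpha\Phi\to0$;  (b) $\omega=1$ and $|\Phi|\to\infty$.

**Lemma 6.** *Let $v$ be a solution and $w$ a supersolution in $D$, both continuous up to $\partial K$.*

1. *If both are $\Phi+O(\omega)$ at the end and $v\le w$ on $\partial K$, then $v\le w$ in $D$.*
2. *If both are $\Phi+o(\omega)$ at the end, then $w\le v$ at some point of $\partial K$.*

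*Proof.* (1) In case (a), $v-w\to0$ at the end, and comparison applies. In case (b), compare $w$ with $(1\pm\varepsilon)v-\varepsilon\max_{\partial K}|v|$, choosing the sign so that this function minus $w$ tends to $-\infty$. Then let $\varepsilon\to0$.

(2) Suppose $w>v$ on $\partial K$. Put $\tilde v=(1+\varepsilon\alpha)v$ in case (a) and $\tilde v=v+\varepsilon$ in case (b). For small $\varepsilon>0$, part (1) gives $\tilde v\le w$. But $\tilde v=\Phi+\varepsilon\omega+o(\omega)$, a contradiction. ∎

**Uniqueness.** Two candidates for $u_K$ have the same boundary constant by Lemma 6(2), and then coincide by Lemma 6(1).

**Existence for smooth $K$.** Choose $M$ so that $K$ is $M$-round at scale $1$. Let $u_\rho$ be the regular solution in the ring between $\partial K$ and $\partial B_\rho$, with values $\Phi(1)$ and $\Phi(\rho)$. Let $\rho$ tend to the end.

Comparison with $\Phi\pm C$ gives $|u_\rho-\Phi|\le C$, and (8) gives $|u_\rho-\Phi|\le C|x|^\alpha$. Thus
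$$|u_\rho-\Phi|\le C\omega. \tag{12}$$
The estimates of Section 3 are uniform in $\rho$. So a subsequence converges to a regular, analytic solution $u$ in $D$ with convex sublevel sets, satisfying (8), (9), (11) and (12).

We claim that $(u-\Phi)/\omega$ has a limit at the end. Let $a$ be its lower limit. In case (a), (8) gives $1+a\alpha>0$. So in both cases $\Phi+a'\omega$ is, near the end, an increasing affine function of $\Phi$ for all $a'$ close to $a$.

For small $\varepsilon>0$, the function $z=u-\Phi-(a-\varepsilon)\omega$ is positive near the end, and $z\le2\varepsilon\omega$ along a sequence of points tending to the end. By (11), $z$ is a difference of two solutions of one uniformly elliptic equation. The Krylov–Safonov Harnack inequality [4, Chapter 4] therefore gives $z\le C\varepsilon\omega$ on the spheres about $0$ through those points. Comparison between consecutive spheres gives $u\le\Phi+(a+C\varepsilon)\omega$ near the end. This proves the claim.

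Now set $u_K=u/(1+a\alpha)$ in case (a) and $u_K=u-a$ in case (b). The scale-invariant $C^{2,\gamma}$ estimates and interpolation give
$$D^j(u_K-\Phi)=o(|x|^{\alpha-j}),\qquad j=0,1,2. \tag{13}$$

**Existence for general $K$.** Take $C^\infty_+$ bodies $K_j\to K$ with $B_{1/M}\subset K_j\subset B_M$. Let $u_j$ be the solutions just constructed, before normalization, extended by the constant $\Phi(1)$ across $\partial K_j$. Let $a_j$ be the corresponding limits.

The bounds (8) and (12) use only the two inclusions, so they are uniform in $j$. Apply Lemma 5 to the rings between $\partial K_j$ and any fixed level sufficiently close to the end. It shows that a subsequence converges locally uniformly to a solution $u$ with convex sublevel sets and $u=\Phi(1)$ on $\partial K$.

On a fixed sphere near the end, $|u_j-u|\le\varepsilon_j\to0$. Lemma 6(1), applied to $u$ and affine images of $u_j$, gives $|u_j-u|\le C\varepsilon_j\omega$ between that sphere and the end. Hence $a_j$ converges to some $a$, and $(u-\Phi)/\omega\to a$. Normalizing as before gives $u_K$. ∎

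**The radii.** By Lemma 6(2), applied to $u_K$ and $\Phi$ in both orders, the boundary value of $u_K$ lies between $\min_{\partial K}\Phi$ and $\max_{\partial K}\Phi$. So $R^\pm(K)$ is well defined.

Uniqueness gives homogeneity and $\mathbb G$-invariance. It also gives translation invariance of $R^+$, because $\Phi(|x-x_0|)-\Phi(|x|)=O(|x|^{\alpha-1})=o(\omega)$ at infinity.

If $K\subset L$, Lemma 6(2) with $w=u_K$ and $v=u_L$ on their common domain gives $R^\pm(K)\le R^\pm(L)$. Monotonicity and homogeneity imply continuity in the Hausdorff metric.

**Proof of (2).** Let $U$ be the equilibrium potential of a $C^\infty_+$ body. We have the identity $kP(D^2v)=\operatorname{div}(P'(D^2v)Dv)$ for smooth $v$. Applied to mollifications of $U$, it expresses the total Hessian mass as a flux through any large sphere.

By (13), $U$ is asymptotic to $-(R^+)^{-\alpha}|x|^\alpha$ together with two derivatives. So the flux is $c\,(R^+)^{-\alpha k}=c\,(R^+)^{N-2k}$. General bodies follow from the weak continuity of Hessian measures under locally uniform convergence [23, 1].

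## 6. Proof of Theorem C

### The inequality

By continuity we may assume that $K,L$ are $C^\infty_+$. Write $R$ for $R^+$ or $R^-$, and let $r\ge1$ or $0<r\le1$ accordingly.

With $t=\Phi(r)$, let $h_K(\cdot,t)$ be the support function of the body bounded by $\{u_K=\Phi(rR(K))\}$. Since $\Phi(rR(K))$ is an increasing affine function of $t$, the function $h_K$ solves (7). By the mean value theorem, the condition $u_K=\Phi+o(\omega)$ is equivalent to
$$h_K=rR(K)+o\big(r^{1-\alpha}\omega(r)\big)\quad\text{uniformly on }S.$$

Put $R_*=R(K)+R(L)$. Define $w$ to equal $\Phi(rR_*)$ on the hypersurface with support function $(h_K+h_L)(\cdot,\Phi(r))$. By Lemma 3, $w$ is a regular supersolution in the domain of $u_{K+L}$. It equals $\Phi(R_*)$ on $\partial(K+L)$. Adding the expansions of $h_K$ and $h_L$ shows that $w=\Phi+o(\omega)$.

Lemma 6(2) now gives $\Phi(R_*)\le\Phi(R(K+L))$, which is the inequality.

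### The equality case

The function $g$ is not strictly convex in general, but the following suffices.

**Lemma 7.** *At $(b,q)=(I,0)$, the Hessian of $g$ satisfies*
$$g''[(\dot b,\dot q),(\dot b,\dot q)]\ge c\big(|\dot q|^2+(\operatorname{tr}\dot b)^2\big).$$

*Proof.* Put $m=n-1$ and
$$\kappa=\frac{n-k}{km}>0,\qquad \delta=\frac{k-1}{m}<1,\qquad \delta'=\frac{k-1}{m-1}\le1,$$
with $\delta'=0$ if $m=1$. For a real symmetric or Hermitian matrix $A=\begin{pmatrix}I+E&z\\z^*&a\end{pmatrix}$ we have
$$\sigma_k(A)=\sigma_k(I+E)+a\,\sigma_{k-1}(I+E)-z^*\sigma_{k-1}'(I+E)z.$$
Let $E^\circ$ denote the trace-free part of $E$. Taylor expansion gives
$$\frac{\sigma_k(A)}{\sigma_{k-1}(I+E)}=a-\delta|z|^2+\kappa\big(m+\operatorname{tr}E-\delta'|E^\circ|^2\big)+O\big((|E|+|z|)^3\big). \tag{14}$$
We compute the coefficient of $\varepsilon^2$ in $g(I+\varepsilon\dot b,\varepsilon\dot q)$.

In the real case, $g$ is (14) with $E=-\varepsilon\dot b+\varepsilon^2\dot b^2$, $z=-\varepsilon\dot q$ and $a=\varepsilon^2|\dot q|^2$, up to terms that do not affect this coefficient. The coefficient is
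$$(1-\delta)|\dot q|^2+\kappa\big(|\dot b|^2-\delta'|\dot b^\circ|^2\big)\ge(1-\delta)|\dot q|^2+\frac\kappa m(\operatorname{tr}\dot b)^2.$$

In the complex case, write $\dot b=\begin{pmatrix}B&v\\v^T&\mu\end{pmatrix}$ on $(\mathbb C\theta)^\perp\oplus\mathbb RJ\theta$. Now $g$ is twice (14), evaluated at $A=T^c$. With real norms and traces for $B$, the coefficients of $\varepsilon^2$ are:

* in $2a$, exactly $|\dot q|^2+|v|^2+\mu^2$;
* in $2\operatorname{tr}E$, exactly $|B|^2+|v|^2$;
* in $2|z|^2$, at most $|\dot q|^2+|v|^2$;
* in $2|E^\circ|^2$, at most $|B^\circ|^2$.

The total is at least $(1-\delta)|\dot q|^2+\mu^2+\frac{\kappa}{2m}(\operatorname{tr}B)^2$. Since $\operatorname{tr}\dot b=\operatorname{tr}B+\mu$, the lemma follows. ∎

Homothetic bodies give equality for $R^+$, by homogeneity and translation invariance. Conversely, suppose that $K,L$ are $C^\infty_+$ and give equality.

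*Step 1: $w$ is a solution.* Lemma 6(1) gives $w\ge u_{K+L}$. At each point, (5) gives a unique $s\ge0$ with $A=D^2w+s\theta\theta^T\in\mathcal E$, where $\theta=Dw/|Dw|$. The matrix $A$ depends continuously on the point, and by Lemma 1,
$$\langle P'(A),D^2(w-u_{K+L})\rangle\le0.$$
By the strong maximum principle, $w-u_{K+L}$ is either identically zero or positive throughout the exterior domain. The second possibility contradicts Lemma 6(2) outside a large ball. So $h_K+h_L$ solves (7).

*Step 2: distant level sets are homothetic.* By Step 1, equality holds in the subadditivity of $G$. Using also the homogeneity of $g$ in $b$, we find that $g$ is affine on the segment joining
$$\Big(\frac{b_K}{r^\alpha\tau_K},\frac{q_K}{\tau_K}\Big)\quad\text{and}\quad\Big(\frac{b_L}{r^\alpha\tau_L},\frac{q_L}{\tau_L}\Big).$$
By (6) and (13), as $r\to\infty$,
$$b_K/r\to R^+(K)I,\qquad r^{\alpha-1}\tau_K\to R^+(K),\qquad q_K/\tau_K\to0$$
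uniformly on $S$, and likewise for $L$. So both endpoints tend to $(I,0)$.

Put $f=\tau_L/\tau_K$ and $Y=(b_L-fb_K)/r$. The segment has direction $(r^{1-\alpha}\tau_L^{-1}Y,\ \nabla\log f)$, and $g''$ vanishes in this direction along it. Lemma 7 and the continuity of $g''$ give
$$|\nabla f|+|\operatorname{tr}Y|\le\varepsilon(r)|Y|\quad\text{on }S,\qquad\varepsilon(r)\to0. \tag{15}$$

Fix a large $r$. Let $\bar f$ be the mean of $f$ over $S$, and put $\psi=(h_L-\bar fh_K)/r$. Then
$$b[\psi]:=\nabla^2\psi+\psi I=Y+(f-\bar f)\,b_K/r.$$
By (15) and Poincaré's inequality, $\|f-\bar f\|_{L^2}\le C\varepsilon(r)\|Y\|_{L^2}$.

The operator $\psi\mapsto\operatorname{tr}b[\psi]=\Delta\psi+(N-1)\psi$ is elliptic on $S$. Its kernel consists of the linear functions, on which $b[\cdot]$ vanishes. Hence
$$\|b[\psi]\|_{L^2}\le C\|\operatorname{tr}b[\psi]\|_{L^2}\le C\varepsilon(r)\|Y\|_{L^2}.$$
It follows that $\|Y\|_{L^2}\le C\varepsilon(r)\|Y\|_{L^2}$. For all large $r$, therefore, $Y=0$ and $f$ is constant on $S$.

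*Step 3: continuation.* Integrating the trace of $b_L=fb_K$ identifies $f$ and gives
$$\Big(\int_Sh_K\Big)\,b_L=\Big(\int_Sh_L\Big)\,b_K$$
for all large $r$.

Both sides are real analytic for $r>1$. Indeed, by Theorem B, $x\mapsto(Du/|Du|,u)$ is an analytic diffeomorphism for $u=u_K$ and $u=u_L$. So the identity holds for all $r>1$, and by continuity at $r=1$. Thus the support function of $L$ differs from a positive multiple of that of $K$ by a linear function. The bodies are homothetic. ∎

## 7. Two examples

Both examples concern the real case.

### Flat faces can propagate

For $k=1$, the potential of every convex ring is analytic, with strictly convex interior level sets. Both properties can fail when $2\le k\le n-1$.

Write $x=(x',x_n)$. Choose convex bodies $K_0\subset\operatorname{int}K_1$, which may have $C^\infty$ boundaries, such that $K_i\subset\{x_n\le i\}$ and $K_i$ contains the disc $\{|x'|\le2n+2,\ x_n=i\}$. We claim that the solution of Theorem A satisfies
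$$u=x_n\quad\text{for }|x'|\le2n,\ 0\le x_n\le1.$$

Comparison gives $u\ge x_n$ in the ring. On the cylinder $\{|x'|\le2n+2,\ 0\le x_n\le1\}$, put
$$\phi=|x'|-2n-x_n^2/2,\qquad w=x_n+(\phi_+)^3.$$
Then $w\ge u$ on the boundary of the cylinder. Where $\phi\le0$ we have $D^2w=0$. Where $\phi>0$, the trace of $D^2w$ on $D\phi^\perp$ is
$$3\phi^2\Big(\frac{n-2}{|x'|}-\frac1{1+x_n^2}\Big)<0.$$
For $k\ge2$, matrices in $\Gamma$ have positive trace on every hyperplane. So $w$ is a supersolution, $u\le w$, and the claim follows.

### The inhomogeneous exterior problem

Question 1.1 of [24] concerns admissible solutions of $\sigma_k(D^2u)=1$ outside a convex body that vanish on its boundary and are asymptotic to a convex quadratic polynomial. It asks whether they must be quasiconvex. That paper answers no for $k\le n/2$. The answer is no for all $n\ge3$ and $1\le k\le n-1$.

Start from the Wang–Bao radial solution recalled in [24]:
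$$v(r)=a\int_1^r(s^k+s^{k-n})^{1/k}ds,\qquad a=\binom nk^{-1/k}.$$
The function $u=v(|x|)-\beta x_1$ is an admissible solution away from $0$. At infinity, $u=\frac a2|x|^2-\beta x_1+c+o(1)$.

The derivative $v'$ decreases from $+\infty$ to a positive minimum and then increases. Take $\beta$ slightly larger than that minimum. Then $\varphi(r)=v(r)-\beta r$ increases, has a strict local maximum, decreases to a value still above $\varphi(0+)\in[-\infty,\infty)$, and increases again.

Since $u\ge\varphi(|x|)$, the sets $\Omega=\{0\}\cup\{u<t\}$ shrink to the origin as $t\downarrow\varphi(0+)$. As $x\to0$, we have $Du/|Du|-x/|x|\to0$, while $|x|D^2u/v'(|x|)$ stays bounded and equals $I$ on $x^\perp$. So $\overline\Omega$ is a $C^\infty_+$ body for $t$ close to $\varphi(0+)$.

The function $u-t$ solves the exterior problem for $\Omega$. It is not quasiconvex, because its restriction to the positive $x_1$-axis has a strict local maximum outside $\overline\Omega$.

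## References

For background on viscosity solutions, see [9].

1. Z. Błocki, Weak solutions to the complex Hessian equation, *Ann. Inst. Fourier* 55 (2005).
2. C. Borell, Capacitary inequalities of the Brunn–Minkowski type, *Math. Ann.* 263 (1983).
3. J. Borcea, P. Brändén, T. Liggett, Negative dependence and the geometry of polynomials, *J. Amer. Math. Soc.* 22 (2009).
4. L. Caffarelli, X. Cabré, *Fully Nonlinear Elliptic Equations*, AMS, 1995.
5. L. Caffarelli, D. Jerison, E. Lieb, On the case of equality in the Brunn–Minkowski inequality for capacity, *Adv. Math.* 117 (1996).
6. L. Caffarelli, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second order elliptic equations III, *Acta Math.* 155 (1985).
7. P. Cardaliaguet, R. Tahraoui, On the strict concavity of the harmonic radius in dimension $N\ge3$, *J. Math. Pures Appl.* 81 (2002).
8. A. Colesanti, P. Salani, The Brunn–Minkowski inequality for $p$-capacity of convex bodies, *Math. Ann.* 327 (2003).
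9. M. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, *Bull. Amer. Math. Soc.* 27 (1992).
10. A. Friedman, On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations, *J. Math. Mech.* 7 (1958).
11. R. Gabriel, A result concerning convex level surfaces of 3-dimensional harmonic functions, *J. London Math. Soc.* 32 (1957).
12. Z. Gao, X.-N. Ma, D. Zhang, The Dirichlet problem of the homogeneous $k$-Hessian equation in a punctured domain, arXiv:2303.07976.
13. Z. Gao, X.-N. Ma, B. Yu, D. Zhang, $C^{1,1}$ regularity global estimates for homogeneous complex Hessian equations on punctured domains, arXiv:2609.14692.
14. L. Gårding, An inequality for hyperbolic polynomials, *J. Math. Mech.* 8 (1959).
15. F. R. Harvey, H. B. Lawson, Dirichlet duality and the nonlinear Dirichlet problem, *Comm. Pure Appl. Math.* 62 (2009).
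16. W. He, L. Xu, M. Zhang, The Gursky–Streets equation and its application to the $\sigma_k$ Yamabe problem, arXiv:1907.12313.
17. L. Lempert, La métrique de Kobayashi et la représentation des domaines sur la boule, *Bull. Soc. Math. France* 109 (1981).
18. J. Lewis, Capacitary functions in convex rings, *Arch. Rational Mech. Anal.* 66 (1977).
19. J. Li, X.-N. Ma, G. Qiu, P. Salani, A Brunn–Minkowski inequality and convexity for the 2-Hessian eigenvalue in convex domains, arXiv:2609.09175.
20. M. Longinetti, P. Salani, On the Hessian matrix and Minkowski addition of quasiconvex functions, *J. Math. Pures Appl.* 88 (2007).
21. X.-N. Ma, D. Zhang, The exterior Dirichlet problem for the homogeneous $k$-Hessian equation, arXiv:2207.13504.
22. L. Silvestre, B. Sirakov, Boundary regularity for viscosity solutions of fully nonlinear elliptic equations, *Comm. Partial Differential Equations* 39 (2014).
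23. N. Trudinger, X.-J. Wang, Hessian measures I, *Topol. Methods Nonlinear Anal.* 10 (1997).
24. B. Wang, C. Wang, Z. Wang, Non-convexity of level sets for solutions to $k$-Hessian equations in exterior domains, arXiv:2603.28138.
25. Z. Wang, L. Xiao, Non-convexity of level sets for $k$-Hessian equations in convex ring, arXiv:2401.07373.
26. L. Xiao, Generalized Minkowski inequality via degenerate Hessian equations on exterior domains, preprint, 2022.
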